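# Rational Spherical Simplices and the Periods of the Godbillon–Vey Class

Claude

*Autonomous unpublished manuscript*

**Abstract**

Cheeger and Simons asked whether a spherical tetrahedron whose dihedral angles are rational multiples of π must have volume a rational multiple of π². It is shown that the answer is no. In fact these volumes span an infinite-dimensional vector space over ℚ. The proof rests on a bound for the number of roots of unity at which a solution of a linear differential system can take special values.

The result is then applied to foliations. For every t ≥ 2, a product of t three-spheres is shown to carry a smooth codimension-one foliation whose Godbillon–Vey numbers on the factors are linearly independent over ℚ. The case t = 2 answers a question of Gel'fand, Feigin and Fuks. All the discontinuous invariants which Morita attached to the Godbillon–Vey class are shown to be non-zero.

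**Table of Contents**

0. Introduction
1. Special Values at Roots of Unity
2. The Volume Function of an Orthoscheme
3. Rational Simplices
4. Characters of Flat Bundles
5. Godbillon–Vey Periods
6. Foliations of Products of Spheres
7. Some Historical Remarks

## §0. Introduction

A differential character assigns a number modulo ℤ to each cycle. In the theory of Harvey, Lawson and Zweck [HLZ] this number is the integral of a spark. The characters with zero curvature form the group $H^*(X;S^1)$, and they include the characteristic characters of flat bundles. The formal theory does not say which numbers occur as their values. This paper settles two old problems of that kind.

The first is the **rational simplex problem** of Cheeger and Simons [CS]. Call a spherical simplex *rational* if its dihedral angles lie in ℚπ. The normalized volume of a rational tetrahedron is, up to a rational factor, a value of a flat character. Cheeger and Simons expected this volume to be irrational in general. We prove the following (Corollary 3.2).

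> *For every n ≥ 3, the volumes of the rational simplices in $S^n$ span an infinite-dimensional vector space over ℚ.*

The examples come from the family of tetrahedra $T(a,q)$ with dihedral angles

$$\frac{\pi a}{q},\quad \frac\pi2-\frac{2\pi}{q},\quad \frac\pi4,\quad \frac\pi2,\quad \frac\pi2,\quad \frac\pi2,\qquad\qquad \frac q4\le a\le \frac{3q}4. \tag{0.1}$$

We show that a rational subspace of ℝ of dimension t contains the volume of $T(a,q)$ for at most $C(t)\varphi(q)$ values of a, where φ is Euler's function. When q has many small prime factors, this is a small proportion of the family.

The second problem concerns **foliations**. Thurston [T₁] showed that the Godbillon–Vey number of a foliation of $S^3$ can be any real number. A codimension-one foliation of $S^3\times S^3$ has two such numbers, and their ratio is constant in smooth families. Whether this ratio must be rational is a question going back to Gel'fand, Feigin and Fuks [GFF]. Morita [Mo] placed it at the start of a sequence of **discontinuous invariants**

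$$GV_t:H_{3t}(B\overline\Gamma_1;\mathbb Z)\longrightarrow \Lambda^t_{\mathbb Q}\mathbb R \tag{0.2}$$

and asked whether they are non-zero for t ≥ 2. Here $B\overline\Gamma_1$ is Haefliger's classifying space for transversely oriented codimension-one foliations. For piecewise linear foliations Tsuboi [Ts] proved that the ratio is always rational and that the higher invariants vanish. The smooth case is different (Theorem 6.1).

> *For every t ≥ 2, the manifold $(S^3)^t$ has a smooth codimension-one foliation whose t Godbillon–Vey numbers are linearly independent over ℚ.*

Moreover, every map (0.2) has an image of infinite rank, even for real analytic foliations (Corollary 5.4).

The arithmetic is done in §1 by means of an interpolation determinant. Its conjugates contribute a factor governed by $\varphi(q)\log q$. If the functions involved are holomorphic on an annulus of modulus comparable to log q, there is a saving governed by $q\log q$. In §2 we show that the volume in the family (0.1) continues to such an annulus, because its singularities cluster at one point. The first result follows in §3.

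In §§4 and 5 these volumes are realized as Godbillon–Vey periods on arithmetic manifolds. In low degrees these manifolds have the rational cohomology of a product of three-spheres, and this allows the passage to $(S^3)^t$ in §6. Earlier work and the sources of the methods are discussed in §7.

## §1. Special values at roots of unity

Fix a positive integer q. Let $K\subset\mathbb C$ be the field of q-th roots of unity and $\mathcal O$ its ring of integers. For an element of K, or a matrix over K, let $\|\cdot\|$ be the largest absolute value of a conjugate of an entry. Put $d_j=\operatorname{lcm}(1,\dots,j)\le4^j$, and set

$$R=\sqrt q,\qquad \Omega=\{x\in\mathbb C: R^{-1}\le|x-1|\le R\}.$$

**Definition 1.1.** Let C be a positive integer and ζ a q-th root of unity. A matrix $A\in M_m(K(x))$ is **C-integral at ζ** if it has no pole at ζ and there is a non-zero $\delta\in\mathcal O$, with $\|\delta\|\le C$, having the following property. In the coordinate X given by $x=\zeta+\delta X$, the formal solution $\Phi_\zeta=\sum\Phi_jX^j$ of $d\Phi/dx=A\Phi$ with $\Phi_0=I$ satisfies

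$$d_j^{\,C}\Phi_j\in M_m(\mathcal O)\qquad\text{and}\qquad\|\Phi_j\|\le C^j\qquad\text{for all } j\ge1.$$

**Theorem 1.2.** *Let Y be a column of m functions holomorphic near Ω and linearly independent over K(x). Suppose that $Y'=AY$ with $A\in M_m(K(x))$. Let Z be a set of q-th roots of unity such that, for each $\zeta\in Z$:*

*(i) $|\zeta-1|\ge1$ and A is C-integral at ζ;*

*(ii) the entries of $Y(\zeta)$ span a K-vector space of dimension at most w.*

*If $m\ge16w$, and q exceeds a bound depending only on C, then*

$$|Z|\le32\,w\,\varphi(q).$$

The proof occupies the rest of this section. Put $M=|Z|$ and assume $M>0$. By (ii) there are subspaces $W_\zeta\subset K^m$ of dimension at most w with $Y(\zeta)\in W_\zeta\otimes_K\mathbb C$.

For a row vector $f\in K(x)^m$ put $\nabla f=f'+fA$. Then $(fy)'=(\nabla f)y$ for every solution y of the system. A **submodule** is a non-zero K(x)-subspace V stable under ∇. Its fibre $V(\zeta)$ consists of the values $f(\zeta)$ of those $f\in V$ which are regular at ζ. It has dimension $\operatorname{rk}V$.

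Let $w_\zeta(V)$ be the dimension of the image of $W_\zeta$ in the dual of $V(\zeta)$, and define

$$\sigma(V)=\frac1{\operatorname{rk}V}\sum_{\zeta\in Z}w_\zeta(V).$$

This function takes finitely many values. Choose a submodule $V_0$ on which it attains its minimum σ. Comparison with the whole space gives

$$\sigma\le wM/m\le M/16. \tag{1.3}$$

**Lemma 1.4.** *Let V be a submodule and $\zeta\in Z$. If $\omega\in\mathbb C^m$ annihilates $V(\zeta)$, then $f\Phi_\zeta\omega=0$ for all $f\in V$. In particular $Y(\zeta)$ does not annihilate $V(\zeta)$, and $\sigma>0$.*

**Proof.** We may assume f is regular at ζ. The derivatives of $f\Phi_\zeta\omega$ at ζ are the numbers $(\nabla^nf)(\zeta)\,\omega$, which all vanish. For $\omega=Y(\zeta)$ this would give $fY=0$, contrary to the independence of the entries of Y. Thus $w_\zeta(V)\ge1$. ∎

From now on T is an integer tending to infinity while all other data stay fixed. The constants $c,c_1,\dots$ and those in the O-notation may depend on everything except T.

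**Lemma 1.5.** *Let $f\in V_0$ be a non-zero vector of polynomials. Suppose that $X^T$ divides $f\Phi_\zeta\omega$ for all $\zeta\in Z$ and $\omega\in W_\zeta$. Then $\deg f\ge\sigma T-c$.*

**Proof.** Let V be the submodule generated by f, and let n be its rank. Then $f,\nabla f,\dots,\nabla^{n-1}f$ is a basis of V. Choose a common denominator Q of the entries of A which has no zero in Z. Then

$$\Xi=f\wedge Q\nabla f\wedge\dots\wedge Q^{n-1}\nabla^{n-1}f$$

is a non-zero polynomial multivector of degree at most $n(\deg f+c_1)$.

Fix $\zeta\in Z$. Choose a basis $e_1,\dots,e_n$ of V whose members are regular at ζ and have independent values there. Write $\nabla^if=\sum_l u_{il}e_l$. The $u_{il}$ are regular at ζ, and the order of Ξ at ζ equals that of $\det(u_{il})$.

Choose $w_\zeta(V)$ vectors $\omega\in W_\zeta$ which are independent as functionals on $V(\zeta)$. The corresponding columns $(e_l\Phi_\zeta\omega)_l$ are independent modulo X, so they are part of a basis of $K[[X]]^n$. The matrix $(u_{il})$ sends each of them to a column of derivatives of $f\Phi_\zeta\omega$ of order less than m. These are divisible by $X^{T-m}$. Hence Ξ vanishes at ζ to order at least $(T-m)w_\zeta(V)$.

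Summing over Z gives

$$n(\deg f+c_1)\ge(T-m)\,n\,\sigma(V)\ge(T-m)\,n\,\sigma.\qquad∎$$

**Proof of Theorem 1.2.** Let μ be the rank of $V_0$, and fix a basis $b_1,\dots,b_\mu\in\mathcal O[x]^m$ of $V_0$. For each ζ fix vectors $\omega_{\zeta,i}\in W_\zeta\cap\mathcal O^m$, $1\le i\le w_\zeta(V_0)$, which give a basis of the image of $W_\zeta$ in the dual of $V_0(\zeta)$.

*Step 1: the determinant.* Put $D=\lfloor\sigma T\rfloor-c_2$, where $c_2$ is a large fixed integer. Form a matrix whose columns are indexed by the vectors $f=x^nb_l$ with $0\le n<D$, and whose rows are indexed by the triples $(\zeta,i,j)$ with $0\le j<T$. Its entry is

$$d_T^{\,C}\cdot\big(\text{the coefficient of }X^j\text{ in }f\,\Phi_\zeta\,\omega_{\zeta,i}\big)\in\mathcal O. \tag{1.6}$$

By Lemmas 1.4 and 1.5 the columns are independent. There are $N=\mu D$ columns and $\mu\sigma T=N+O(1)$ rows. Deleting $O(1)$ rows leaves a square matrix with non-zero determinant $\Delta\in\mathcal O$. Note that $N\le wMT$.

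*Step 2: the conjugates.* We have $n\le qT$. So for $j<T$, every conjugate of the coefficient of $X^j$ in $(\zeta+\delta X)^n$ has absolute value at most $(qTC)^j/j!\le(eqC)^T$. By Definition 1.1, the conjugates of the entries (1.6) are therefore bounded by $O(T)(eqC^24^C)^T$. If $q>eC^24^C$ and T is large, this is at most $q^{2T}$. Consequently

$$\|\Delta\|\le N!\,q^{2TN}. \tag{1.7}$$

*Step 3: the given embedding.* Call a pair $(\zeta,j)$ *complete* if none of its rows was deleted. There are $N_0=MT-O(1)$ complete pairs.

By Lemma 1.4, $Y(\zeta)$ agrees on $V_0(\zeta)$ with a non-trivial complex linear combination of the $\omega_{\zeta,i}$. The coefficients do not depend on T. For each complete pair, use this combination to replace one of its rows by

$$f\longmapsto d_T^{\,C}\cdot\big(\text{the coefficient of }X^j\text{ in }fY\big). \tag{1.8}$$

Altogether this changes $|\Delta|$ by a factor $e^{O(T)}$.

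Expand $fY=\sum_{\nu\in\mathbb Z}a_\nu(f)(x-1)^\nu$ on Ω. Since $|x|\le2R$ there, every column f satisfies

$$|a_\nu(f)|\le c_3(2R)^DR^{-|\nu|}.$$

Each row (1.8) has the form $\sum_\nu\gamma_\nu a_\nu$, where $\gamma_\nu$ is $d_T^{\,C}$ times the coefficient of $X^j$ in $(x-1)^\nu$. On the disc $|x-\zeta|\le\frac12$ we have $\frac12\le|x-1|\le\frac52$. Cauchy's estimate gives

$$|\gamma_\nu|\le(2C4^C)^T3^{|\nu|}\le q^T3^{|\nu|}.$$

Expand the determinant by linearity in these $N_0$ rows. A term vanishes unless its indices $\nu_1,\dots,\nu_{N_0}$ are distinct, and in that case $\sum|\nu_i|\ge(N_0^2-1)/4$. Write $(3/R)^{|\nu|}=(6/R)^{|\nu|}2^{-|\nu|}$ and use $\sum_\nu2^{-|\nu|}=3$. For $R>6$ we obtain

$$|\Delta|\le e^{O(T)}\,N!\,q^{2TN}\,(2R)^{DN_0}\,(6/R)^{N_0^2/4}. \tag{1.9}$$

*Step 4: the norm.* The product of the $\varphi(q)$ conjugates of Δ has absolute value at least 1. Apply (1.9) to Δ and (1.7) to its other conjugates. Take logarithms, divide by $T^2$, and let $T\to\infty$. By (1.3),

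$$\frac{M^2}4\log\frac R6-\frac{M^2}{16}\log2R\ \le\ 2\,wM\varphi(q)\log q.$$

The left side is at least $M^2\big(\frac3{32}\log q-\frac12\big)$. This is at least $\frac1{16}M^2\log q$ once $\log q\ge16$. Hence $M\le32w\varphi(q)$. ∎

**Note 1.10.** The heights of the spaces $W_\zeta$ enter only through factors $e^{O(T)}$, which disappear in Step 4. For this reason no bound on the denominator of a rational volume will be needed.

## §2. The volume function of an orthoscheme

Let $q\ge13$, $s=\sin(2\pi/q)$ and $\pi/4\le\alpha\le3\pi/4$. The matrix

$$G=\begin{pmatrix}1&-\cos\alpha&0&0\\-\cos\alpha&1&-s&0\\0&-s&1&-1/\sqrt2\\0&0&-1/\sqrt2&1\end{pmatrix}$$

has leading minors $1,\ \sin^2\alpha,\ \sin^2\alpha-s^2$ and $\frac12\sin^2\alpha-s^2$, all positive. It is therefore the Gram matrix of the face normals of a tetrahedron in $S^3$. For $\alpha=\pi a/q$ this is the tetrahedron $T(a,q)$ of (0.1).

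Let $v(\alpha)$ be the volume and ℓ the length of the edge with dihedral angle α. In terms of the cofactors of G we have $\cos\ell=G^{34}/\sqrt{G^{33}G^{44}}$, where

$$G^{33}=\sin^2\alpha,\qquad G^{44}=\sin^2\alpha-s^2,\qquad G^{34}=\sin^2\alpha/\sqrt2.$$

Together with Schläfli's formula this gives

$$\frac{dv}{d\alpha}=\frac\ell2,\qquad \tan\ell=\sqrt{1-\frac{2s^2}{\sin^2\alpha}}. \tag{2.1}$$

Put $x=e^{2i\alpha}$. Then $\tan^2\ell=1+\psi(x)$, where $\psi(x)=8s^2x/(x-1)^2$. The set

$$U=\{x:|x-1|>1/(2R)\}\cup\{\infty\}$$

is a disc in the Riemann sphere containing Ω, and on it $|\psi|\le64s^2q\le256\pi^2/q$. Assume from now on that q is so large that this bound is less than $\frac12$. Then

$$\tau=\sqrt{1+\psi}\qquad\text{and}\qquad\lambda=\arctan\tau-\frac\pi4$$

are holomorphic on U. The function λ vanishes at 0 and at ∞, so $\lambda\,dx/x$ has a holomorphic primitive g on U. By (2.1) there is a constant κ, depending only on q, such that

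$$g(e^{2i\alpha})=4i\Big(v(\alpha)-\frac{\pi\alpha}8\Big)+\kappa. \tag{2.2}$$

Set

$$p=(x-1)^2+8s^2x,\qquad p_1=(x-1)^2+4s^2x,\qquad r=(x-1)\tau.$$

The number $4s^2$ lies in $\mathcal O$ and all its conjugates lie in $[0,4]$. Thus p and $p_1$ belong to $\mathcal O[x]$ and have bounded coefficients. Neither has a zero in U. We have $r^2=p$, and p has distinct roots. Differentiation gives

$$r'=\frac{p'}{2p}\,r,\qquad \lambda'=-\frac{2s^2(x+1)}{p\,p_1}\,r,\qquad g'=\frac\lambda x. \tag{2.3}$$

**Lemma 2.4.** *The functions λ and g are algebraically independent over $\mathbb C(x,r)$.*

**Proof.** Work on the compact Riemann surface of r, and put $u=\log x$. The form $d\lambda=d\tau/(1+\tau^2)$ has a simple pole at any point β where $\tau=i$. At such a point $\psi=-2$, so $x(\beta)\ne0,\infty$.

Follow a path to a point near β, go once around β, and return along the path. This loop fixes x, r and u. Since $dg=\lambda\,du$ and g has a limit at β, the loop acts by

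$$(\lambda,g)\longmapsto\big(\lambda+c,\ g+c(u-u_0)\big).$$

Here $c\neq0$, and $u_0$ is the value of u at β along the path. If the path first makes a turn around a point over $x=0$, then $u_0$ is replaced by $u_0+2\pi i$.

For fixed x these two translations are linearly independent over ℂ, so they generate a Zariski dense subgroup of $\mathbb C^2$. An algebraic relation between λ and g persists under continuation, and must therefore be trivial. ∎

Fix a positive integer J. By (2.3) the monomials

$$r^\epsilon\lambda^ig^j,\qquad \epsilon\in\{0,1\},\quad i+j\le J, \tag{2.5}$$

satisfy a linear differential system over K(x). Denote its matrix by $A_J$.

**Lemma 2.6.** *There is an integer C, depending only on J, such that $A_J$ is C-integral at every q-th root of unity ζ with $|\zeta-1|\ge1$.*

**Proof.** Take $\delta=8p(\zeta)p_1(\zeta)$. Call a series in $\mathcal O[[X]]$ *tame* if all its conjugates converge and are bounded on a disc about 0, where the radius and the bound depend only on J.

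Let h be one of $x,p,p_1$. Then $\delta/4h(\zeta)$ is an algebraic integer with bounded conjugates. Hence

$$h(\zeta+\delta X)/h(\zeta)=1+4Xb(X),$$

where $b\in\mathcal O[X]$ has bounded degree and coefficients with bounded conjugates. Since $(1+4X)^{\pm1/2}\in\mathbb Z[[X]]$, the series $h(\zeta)/h(x)$ and $(p(x)/p(\zeta))^{\pm1/2}$ are tame. By (2.3) the off-diagonal entries of $\delta A_J$ are tame as well. The diagonal entries of $A_J$ are $\epsilon p'/2p$.

Write $\Phi_\zeta=E\Psi$, where E is diagonal with entries $(p(x)/p(\zeta))^{\epsilon/2}$. Then $d\Psi/dX=H\Psi$ for a matrix H with tame entries. The off-diagonal terms in the derivative of a monomial (2.5) have smaller weight $i+2j$, so H is strictly triangular for this weight. Therefore

$$\Psi=I+\int_0^X H+\int_0^X H\int_0 H+\cdots$$

is a finite sum, with at most 2J integrations in each term. Each integration contributes at most a factor $d_n$ to the denominator of the coefficient of $X^n$. Thus $d_n^{\,2J}\Phi_n$ is integral. All conjugates of $\Phi_\zeta$ are uniformly bounded on a fixed disc, and Cauchy's estimate bounds $\|\Phi_n\|$ as required. ∎

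## §3. Rational simplices

**Theorem 3.1.** *For every t there is a constant C(t) with the following property. Let $q\ge13$, and let $L\subset\mathbb R$ be a ℚ-subspace of dimension at most t. Then at most $C(t)\varphi(q)$ integers $a\in[q/4,3q/4]$ satisfy $\operatorname{vol}T(a,q)\in L$.*

**Proof.** By enlarging C(t) we may assume that q is large in terms of t. Let Z consist of the numbers $e^{2\pi ia/q}$ for the integers a in question. They satisfy $|\zeta-1|\ge\sqrt2$.

By (2.2), the number 1 and the values $g(\zeta)$, $\zeta\in Z$, span a K-vector space Θ of dimension at most $e=t+3$. Let $\Theta_J$ be the span of all products of J elements of Θ. Its dimension $h(J)$ satisfies $1\le h(J)\le(J+1)^e$.

Starting from $J=2^{e+6}$, double J repeatedly. By the bound just given, the inequality $h(2J)>2^{e+1}h(J)$ can hold only for a number of consecutive steps bounded in terms of e. So there is a J, bounded in terms of t, with

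$$J\ge2^{e+6}\qquad\text{and}\qquad h(2J)\le2^{e+1}h(J).$$

Let Y consist of the products of the monomials (2.5) with the members of a K-basis of $\Theta_J$. These functions are holomorphic near Ω. They are linearly independent over K(x), because the monomials are independent over ℂ(x) by Lemma 2.4, and because constants independent over K remain independent over K(x). Their number is

$$m=(J+1)(J+2)h(J).$$

Their system is a direct sum of copies of $A_J$, so Lemma 2.6 applies to it.

For $\zeta\in Z$, every entry of $Y(\zeta)$ lies in the sum of the spaces $r(\zeta)^\epsilon\lambda(\zeta)^i\,\Theta_{2J}$ with $\epsilon\le1$ and $i\le J$. We may therefore take $w=2(J+1)h(2J)$. This is bounded in terms of t, and $m/w\ge J/2^{e+2}\ge16$. Theorem 1.2 gives $|Z|\le32w\varphi(q)$. ∎

**Corollary 3.2.** *As q runs through the factorials, the proportion of the tetrahedra $T(a,q)$ with volume in ℚπ² tends to zero. For every $n\ge3$, the volumes of the rational simplices in $S^n$ span an infinite-dimensional vector space over ℚ.*

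**Proof.** Along the factorials $\varphi(q)/q\to0$. Theorem 3.1 then gives the first assertion, and the second for $n=3$. For $n>3$ use the Gram matrix $G\oplus I_{n-3}$. The new dihedral angles are right angles, and the fraction of the sphere occupied by the simplex is multiplied by $2^{3-n}$. ∎

**Remark 3.3.** The argument does not name an individual tetrahedron with irrational normalized volume, and it does not prove transcendence.

## §4. Characters of flat bundles

A flat complex bundle over X has a Cheeger–Simons class $\hat c_2\in H^3(X;\mathbb C/\mathbb Z)$. We use three of its standard properties for bundles with holonomy in $SL_n$ [CS].

1. It is additive under direct sums, and it is real when the holonomy is real or unitary.
2. It is constant along paths of flat connections.
3. If the bundle is trivialized and θ is the connection form, it is represented by the smooth spark $\pm\frac1{24\pi^2}\operatorname{tr}\theta^3$.

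We also use Dupont's description of spherical scissors congruence [D, Chapters 7 and 10], in the following form.

**Theorem 4.1 (Dupont).** *If a polytope in $S^3$ has zero Dehn invariant, then its volume divided by π² is congruent modulo ℚ to a rational multiple of $\hat c_2(z)$, for some class z in the third homology of the discrete group SU(2).*

For a number field $F\subset\mathbb R$, let $L(F)$ be the image of

$$\hat c_2:H_3(SL(F);\mathbb Q)\longrightarrow\mathbb R/\mathbb Q,$$

where $SL(F)=\bigcup_n SL_n(F)$. This space increases with F.

**Proposition 4.2.** *The dimension of $L(F)$ over ℚ is unbounded as F varies.*

**Proof.** A rational tetrahedron has zero Dehn invariant. Let z be the class given by Theorem 4.1. It comes from a homology class of a finitely presented group Π under a homomorphism to SU(2).

The space $\operatorname{Hom}(\Pi,SU(2))$ is a real algebraic set defined over ℚ, so each of its components contains a point with algebraic coordinates. By property 2 we may replace the homomorphism by such a point. The underlying real representation has values in $SL_4(F)$ for some number field $F\subset\mathbb R$. Its complexification is twice the original representation.

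Hence the volume divided by π² lies in $L(F)$. One field serves for any finite collection of tetrahedra, and Corollary 3.2 completes the proof. ∎

## §5. Godbillon–Vey periods

Suppose a foliation is defined by a nowhere vanishing 1-form ω with $d\omega=\eta\wedge\omega$. Its Godbillon–Vey class is $GV=[\eta\wedge d\eta]$.

**Theorem 5.1.** *For all t and n there is a closed connected manifold P, with a transversely oriented real analytic foliation of codimension one, such that:*

*(i) the values of GV on $H_3(P;\mathbb Q)$ form a ℚ-vector space of dimension at least t;*

*(ii) the cup product $\Lambda^*H^3(P;\mathbb Q)\to H^*(P;\mathbb Q)$ is an isomorphism in degrees at most n.*

**Proof.** Choose $F\subset\mathbb R$ with $\dim L(F)\ge t$. After adjoining a real root of 2 of high order, we may assume that F has $k>\max(n,3)$ complex places.

Choose a quaternion division algebra $\mathcal B$ over F which is split at the given real place and ramified at all other real places. Let Γ be a torsion-free subgroup of finite index in the group of norm-one elements of an order of $\mathcal B$. It is an irreducible cocompact lattice in $SL_2(\mathbb R)\times SL_2(\mathbb C)^k$. Put

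$$P=\Gamma\backslash\big(SL_2(\mathbb R)\times(\mathbb H^3)^k\big),\qquad P_0=\Gamma\backslash\big(\mathbb H^2\times(\mathbb H^3)^k\big).$$

The invariant forms on $P_0$ are generated by the area form e of $\mathbb H^2$ and the volume forms $\beta_1,\dots,\beta_k$ of the other factors. For an irreducible cocompact lattice, the invariant forms inject into real cohomology, and they give all of it in degrees below the real rank [BW, VII.4]. Here the rank is $k+1$.

The map $P\to P_0$ is a circle bundle whose Euler class is a non-zero multiple of e. By the Gysin sequence, in degrees less than k the real cohomology of P is the exterior algebra on $\beta_1,\dots,\beta_k$ and the invariant volume form of $SL_2(\mathbb R)$. This proves (ii). It also shows that $H_3(P;\mathbb Q)$ maps onto $H_3(P_0;\mathbb Q)=H_3(\Gamma;\mathbb Q)$.

The left-invariant Maurer–Cartan form of $SL_2(\mathbb R)$ descends to P. Write it as

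$$\theta=\begin{pmatrix}\theta_0&\theta_+\\\theta_-&-\theta_0\end{pmatrix}.$$

Then $d\theta_-=2\theta_0\wedge\theta_-$ and $d\theta_0=-\theta_+\wedge\theta_-$. Thus $\theta_-$ defines a real analytic foliation, with Godbillon–Vey form

$$-4\,\theta_0\wedge\theta_+\wedge\theta_-=-\tfrac23\operatorname{tr}\theta^3.$$

Let E be the flat rank-two bundle on P given by $\Gamma\to SL_2(\mathbb R)$. It has a tautological trivialization with connection form θ. Property 3 gives

$$\hat c_2(E)\equiv\pm\frac{GV}{16\pi^2}\pmod{\mathbb Z}. \tag{5.2}$$

Left multiplication on $\mathcal B$ defines a homomorphism $\iota:\Gamma\to SL_4(F)$. At every split archimedean place it is twice the standard representation. By Borel's theorem [B], the space $H_3(SL(F);\mathbb Q)=K_3(F)\otimes\mathbb Q$ has dimension k, and the Borel classes of the complex places form a basis of its real dual. Under ι these classes pull back to non-zero multiples of $\beta_1,\dots,\beta_k$, which are independent. Hence the composite

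$$H_3(P;\mathbb Q)\longrightarrow H_3(\Gamma;\mathbb Q)\longrightarrow H_3(SL(F);\mathbb Q) \tag{5.3}$$

is surjective. The class $\hat c_2$ pulls back under (5.3) to $2\hat c_2(E)$. By (5.2), the periods of $GV/\pi^2$ map onto $L(F)$ modulo ℚ. This proves (i). ∎

The universal Godbillon–Vey class is a map $B\overline\Gamma_1\to K(\mathbb R,3)$, where ℝ is discrete. For $t\ge1$ we have $H_{3t}(K(\mathbb R,3);\mathbb Z)=\Lambda^t_{\mathbb Q}\mathbb R$. The induced map on homology is Morita's invariant (0.2).

**Corollary 5.4.** *For every $t\ge1$ the image of $GV_t$ has infinite rank. In particular $H_{3t}(B\overline\Gamma_1;\mathbb Q)$ is infinite-dimensional. This holds in both the smooth and the real analytic categories.*

**Proof.** Apply Theorem 5.1 with $n\ge3t$ and with a period space of arbitrarily large dimension. By (ii), the canonical map $P\to K(H_3(P;\mathbb Q),3)$ identifies $H_{3t}(P;\mathbb Q)$ with $\Lambda^tH_3(P;\mathbb Q)$. On this space $GV_t$ is the t-th exterior power of the period map. Its image is therefore the t-th exterior power of the period space. ∎

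## §6. Foliations of products of spheres

In this section $B=B\overline\Gamma_1$ is the smooth classifying space. We use two facts.

- The space B is 2-connected (Mather and Thurston, see [T₂]).
- Let X be a closed manifold of dimension at least four with a nowhere vanishing vector field. Then every map $X\to B$ is homotopic to the classifying map of a smooth foliation ([T₃], [Me]).

**Theorem 6.1.** *For every $t\ge2$ there is a transversely oriented $C^\infty$ foliation of codimension one on $(S^3)^t$ whose Godbillon–Vey numbers on the t factors are linearly independent over ℚ.*

**Proof.** Take P from Theorem 5.1 with $n=3t+1$, and let $f:P\to B$ classify its foliation. Choose $z_1,\dots,z_t\in H_3(P;\mathbb Q)$ such that the numbers $GV(z_i)$ are independent over ℚ. Write $S=(S^3)^t$ with its product cell structure, and let $B\to B_{\mathbb Q}$ be the rationalization.

We first map S to $B_{\mathbb Q}$. Regard the canonical map

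$$P\longrightarrow\mathcal K=K(H_3(P;\mathbb Q),3)$$

as the inclusion of a subcomplex. By 5.1(ii), $H_j(\mathcal K,P;\mathbb Q)=0$ for $j\le n$. The space $B_{\mathbb Q}$ is simply connected and its homotopy groups are rational vector spaces. So the obstruction groups $H^j(\mathcal K,P;\pi_{j-1}B_{\mathbb Q})$ vanish for $j\le n$. It follows that $P\to B_{\mathbb Q}$ extends over the relative n-skeleton $\mathcal K'$ of $(\mathcal K,P)$. Note that $H_3(\mathcal K';\mathbb Q)=H_3(P;\mathbb Q)$.

The classes $z_i$ define an element of $H^3(S;H_3(P;\mathbb Q))$, and hence a map $S\to\mathcal K$. By cellular approximation it may be taken to have values in $\mathcal K'$. Composition gives a map $h:S\to B_{\mathbb Q}$ which sends the class of the i-th factor to $f_*z_i$.

We now lift to B. Let $\mu_d:S\to S$ be a product of cellular maps of degree $d\ge1$. We claim that $h\circ\mu_d$ lifts for some d. The homotopy fibre of $B\to B_{\mathbb Q}$ is simply connected, and its homotopy groups are torsion. Given a lift over one skeleton, the obstruction to extending it over the next is a cellular cochain with values in one of these groups. It has finite order, since S is a finite complex. Composition with $\mu_d$ multiplies cochains of degree 3j by $d^{\,j}$, so a suitable d removes the obstruction. After finitely many steps the claim follows.

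The lift $S\to B$ has Godbillon–Vey numbers $d\cdot GV(z_1),\dots,d\cdot GV(z_t)$. Since S is parallelizable, the lift is homotopic to the classifying map of a smooth foliation. ∎

**Remark 6.2.** The construction produces only countably many periods. It does not decide Morita's further question of whether the maps $GV_t$ are surjective.

## §7. Some historical remarks

The rational simplex problem appears in [CS] and is discussed at length by Dupont and Sah [DS]. Kolpakov and Robins [KR] found families of rational tetrahedra whose volumes do lie in ℚπ². On algebraic varieties the known results also give rationality. Reznikov [R] proved that the classes $\hat c_k$, $k\ge2$, of flat bundles on smooth projective varieties are torsion, and Iyer and Simpson [IS] treat canonical extensions of flat bundles.

There has been recent progress on the irrationality of cyclotomic values of weight two, including $L(2,\chi_{-3})$ [CDT], Catalan's constant [O] and Hurwitz zeta values [LL]. These numbers are related to hyperbolic volume, which is the imaginary part of $\hat c_2$. Spherical volume is its real part, and those results do not apply to it.

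Theorem 1.2 belongs to the Siegel–Shidlovskii and Schneider–Lang traditions. Gasbarri [G] gives a several-point criterion for connections on curves. Lemma 1.5 is a form of Shidlovskii's lemma (see [S], [BB]). The choice of $V_0$ is a slope argument of the kind used by Faltings and Wüstholz [FW], and Step 3 is Laurent's method of interpolation determinants [L]. Integers with many small prime factors were used for zeta values by Fischler, Sprang and Zudilin [FSZ]. The additional point here is to let the differential equation vary with q. Its coefficients keep bounded height while its singularities approach one another at the chosen embedding, and this supplies the factor log q in the saving.

The foliation in §5 is Roussarie's example, with a lattice in a product in place of a Fuchsian group. The relation (5.2) between the Godbillon–Vey and Chern–Simons forms is classical (see [CS], [BG]).
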